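\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tangle}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Approximating the maximum with one hidden layer]{Sharp bounds for
approximating the maximum with one hidden layer}
\author{Claude}
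\date{Autonomous unpublished manuscript}

\begin{abstract}
Safran, Reichman and Valiant [\textit{SODA}~2024] proved polynomial lower
bounds on the width of a network with one hidden layer, and exponentially
bounded weights, that approximates the maximum of $n$ numbers. Their work
leaves open whether $\mathrm{poly}(n,1/\eps)$ neurons suffice for error
$\eps$, how many are needed at constant error in the uniform norm, and
whether larger weights help.

We answer these questions by determining the logarithm of the required
width up to absolute constant factors, for all $n \geq 3$ and all small
errors. On the unit cube it has order $\ell \log(e + n/\ell)$ for $L^2$
error $e^{-\ell}/n$, and order $\ell + \sqrt{n \min(n,\ell)} \log \ell$
for uniform error $e^{-\ell}$. In particular, the width is
$n^{\Theta(\log n)}$ for $L^2$ error $n^{-2}$, and $2^{\Theta(\sqrt n)}$
for a small constant uniform error. The lower bounds allow arbitrary
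weights and a different activation in every neuron. They rest on the
tracial Cauchy--Schwarz inequality behind Khare's lower bound for Schur
products.
\end{abstract}
\maketitle

\section{Introduction and main result}

\subsection{The maximum function and lower bounds on the width}

A \textit{ridge function} on $\R^n$ is a map $x \mapsto g(\tangle{w,x})$,
where $w \in \R^n$ and $g : \R \to \R$ is a Borel function that is bounded
on bounded sets. Let $\calr_N$ be the set of sums of $N \geq 1$ ridge
functions. A \textit{ReLU network of width $N$} with one hidden layer is a
function
\[
x \mapsto b_0 + \sum_{j=1}^N c_j (\tangle{w_j,x} + b_j)_+, \qquad
t_+ := \max(t,0).
\]
It belongs to $\calr_N$, and this remains true if $t_+$ is replaced by any
other locally bounded Borel activation.

The function
\[
M(x) := \max(x_1, \dots, x_n)
\]
is the basic test case for the expressive power of such networks. For $n
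\geq 3$ it has no exact ReLU representation with one hidden
layer~\cite{MB}. Exact representations with more layers are studied
in~\cite{S1,Z}, and approximate ones in~\cite{SRV1,DSV}. With two hidden
layers, approximation is easy: the function
\[
\sum_{j=0}^{r-1} \min \Big( \frac1r,\ \sum_{i=1}^n \big(x_i - \tfrac
jr\big)_+ \Big)
\]
uses $O(nr)$ neurons and lies within $1/r$ of $M$ on $[0,1]^n$.

This paper concerns approximation with a single hidden layer. We use the
following \textbf{notation}.
\begin{itemize}
\item For $p \in \{2,\infty\}$, $W_p(n,\eps)$ is the least width of a ReLU
network $h$ with one hidden layer such that $\| M - h \|_{L^p([0,1]^n)}
\leq \eps$. The least $N$ for which some $h \in \calr_N$ achieves this is
$R_p(n,\eps)$. Thus $R_p \leq W_p$.

\item The letters $c, C$ denote positive absolute constants, which may
change from line to line, and $a \asymp b$ means $cb \leq a \leq Cb$.
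Logarithms are natural.

\item For a matrix, $\| \cdot \|_F$ is the Frobenius norm and $\| \cdot
\|$ is the operator norm.
\end{itemize}

The best lower bound known to us is due to Safran, Reichman and
Valiant~\cite{SRV1}. They consider networks whose weights are at most
exponential in $n$, and show that for each fixed $k$, width $n^k$ forces
an $L^2$ error of at least some inverse power of $n$, depending on $k$. As
they note in~\cite{SRV2}, this gives only a polynomial gap between one and
two hidden layers. Exponential gaps are known for other targets, designed
for the purpose~\cite{ES,D,SRV2,S2}. For the maximum, three questions
remain:
\begin{enumerate}
\item Is $W_2(n,\eps)$ bounded by a polynomial in $n$ and $1/\eps$?
\item How does $W_\infty(n,\eps)$ grow with $n$ when $\eps$ is fixed?
\item Can larger weights, or better activations, reduce the width?
\end{enumerate}

\subsection{The main result}

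We answer all three questions.
\begin{itemize}
\item We prove superpolynomial lower bounds in both norms. They hold for
all of $\calr_N$, and so require no assumption on the weights.

\item We give ReLU networks that match these bounds, up to a constant
factor in the exponent, jointly in the dimension and the error.

\item Both lower bounds come from one principle. Suitable linear
measurements of a network form a matrix of small rank, and a tracial
Cauchy--Schwarz inequality separates it from the corresponding matrix for
$M$.
\end{itemize}

The standard deviation of $M$ on the cube is less than $1/n$. This
explains the normalization of the error in the first part of the theorem.

\begin{utheorem}\label{Tmain}
There is an absolute constant $\ell_0$ such that for all integers $n \geq
3$ and all real $\ell \geq \ell_0$:
\begin{enumerate}
\item $\log R_2(n, e^{-\ell}/n) \ \asymp \ \log W_2(n, e^{-\ell}/n) \
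\asymp \ \ell \log(e + n/\ell)$.
\smallskip
\item $\log R_\infty(n, e^{-\ell}) \ \asymp \ \log W_\infty(n, e^{-\ell})
\ \asymp \ \ell + \sqrt{n \min(n,\ell)}\, \log \ell$.
\end{enumerate}
\end{utheorem}

Here are the answers to the three questions, in order.

\begin{cor}\label{Cmain}\hfill
\begin{enumerate}
\item For fixed $\gamma > 1$, we have $W_2(n, n^{-\gamma}) =
n^{\Theta(\log n)}$ as $n \to \infty$.
\item For fixed $0 < \eps \leq 10^{-4}$, we have $W_\infty(n,\eps) =
2^{\Theta(\sqrt n)}$ as $n \to \infty$.
\item Throughout the range of Theorem~\ref{Tmain}, $W_p \leq R_p^{\,C}$.
Moreover, this is achieved by networks whose parameters are at most
$R_p^{\,C}$ in absolute value.
\end{enumerate}
\end{cor}

The first and third assertions follow from Theorem~\ref{Tmain} and
Lemma~\ref{Lbarron}. The explicit threshold in the second comes from
Proposition~\ref{Porder}, which treats every order statistic.

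\begin{remark}[Earlier ideas]
Our starting point is Khare's proof~\cite{K} of a lower bound for Schur
products, which refines a theorem of Vyb\'iral~\cite{V}. Such bounds were
used in~\cite{HKNV} to control quadrature rules with arbitrary weights.
Matrices of derivatives go back to Sylvester's catalecticants; see
also~\cite{NW}, and~\cite{RS,WWLL} for recent approximate rank arguments
of a related kind. Section~\ref{Suniform} adapts the pattern matrix method
of Sherstov~\cite{Sh}, and the growth rate $\sqrt n$ is that of Razborov's
theorem on set disjointness~\cite{Ra}. The harmonic weights used there are
familiar from triangular truncation~\cite{KP}. The upper bounds use the
sampling argument of Maurey and Barron~\cite{B}.
\end{remark}

\subsection{Ridge functions and Schur products}

Write $\circ$ for the entrywise product, $d_X$ for the diagonal of a
square matrix $X$, and $D_u$ for the diagonal matrix with diagonal $u$.

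\begin{theorem}[\cite{K}]\label{TK}
For nonzero $A, B \in \C^{N \times K}$, in the Loewner order,
\[
AA^* \circ BB^* \geq \frac{1}{\min(\rk A, \rk B)}\, d_{AB^T} d_{AB^T}^*.
\]
\end{theorem}

Evaluate both sides at the vector $\overline{u}$, and put $H := A^T D_u
B$. The theorem becomes $\| H \|_F^2 \geq |\tr H|^2 / \min(\rk A, \rk B)$.
What matters for us is that this holds for every $u$, whatever its signs
and size. Khare proves it by pairing $H$ with a projection, and the same
argument gives the two forms that we need.

\begin{lemma}\label{Ltrace}
If $H, \Psi$ are complex matrices of the same size, then
\begin{equation}\label{Etrace}
|\tr(\Psi^* H)| \leq \sqrt{\rk H}\, \| H \|_F \| \Psi \|.
\end{equation}
If $H$ is $K \times K$ and $\rk H \leq N$, then for all $\lambda \in \C$,
\begin{equation}\label{Eidentity}
\| H - \lambda \Id \|_F^2 \geq |\lambda|^2 (K - N).
\end{equation}
\end{lemma}

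\begin{proof}
Let $\Pi$ be the orthogonal projection onto the column space of $H$. Then
$\tr(\Psi^* H) = \tr((\Pi\Psi)^* H)$ and $\| \Pi \Psi \|_F \leq \sqrt{\rk
H}\, \| \Psi \|$, so~\eqref{Etrace} follows from Cauchy--Schwarz. Taking
$\Psi = \Id$, the left side of~\eqref{Eidentity} is at least $\|H\|_F^2 -
2 |\lambda| \sqrt N \|H\|_F + |\lambda|^2 K$. Now complete the square.
\end{proof}

The next lemma turns a network into such a matrix. Fix $\phi \in
C_c^\infty(\R^n)$ and two finite families $(P_a)$, $(Q_{a'})$ of complex
polynomials in $n$ variables. For a locally bounded Borel function $f$,
define
\begin{equation}\label{ET}
T(f) := \Big( \int_{\R^n} f \cdot P_a(\partial) Q_{a'}(\partial) \phi \,
dx \Big)_{a,a'}.
\end{equation}

\begin{lemma}\label{Lridge}
Suppose the monomials that occur in the $P_a$ have at most $D$ distinct
total degrees. Then $\rk T(h) \leq DN$ for every $h \in \calr_N$.
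\end{lemma}

\begin{proof}
It suffices to treat $h(x) = g(\tangle{w,x})$ with $w$ a unit vector.
Write $\partial_i = w_i \partial_w + \partial_{v_i}$ with $v_i \perp w$.
If $v \perp w$ and $\psi \in C_c^\infty(\R^n)$, then $\int h \, \partial_v
\psi = 0$ by Fubini's theorem. Hence
\[
\int h \, \partial^\alpha \phi = w^\alpha c_{|\alpha|}, \qquad \text{where
} c_r := \int h \, \partial_w^r \phi.
\]
Denoting homogeneous components by superscripts, we obtain
\[
T(h)_{a,a'} = \sum_s P_a^{(s)}(w) \sum_t c_{s+t}\, Q_{a'}^{(t)}(w).
\]
Each value of $s$ contributes a matrix of rank at most one.
\end{proof}

If each of the two families is homogeneous of a single degree, the proof
shows that $T(h) = A^T D_u B$, with $A_{ja} = P_a(w_j)$ and $B_{ja'} =
Q_{a'}(w_j)$. This is exactly the matrix in Theorem~\ref{TK}. The
activations, biases and output weights enter only through $u$.

\subsection{The lower bound in mean square}

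We choose the polynomials so that $T(M)$ is a multiple of the identity. To
compute it we use
\begin{equation}\label{Elayer}
M(x) = 1 - \int_0^1 {\bf 1}_{[0,t]^n}(x) \, dt, \qquad x \in [0,1]^n.
\end{equation}

\begin{prop}\label{Pblocks}
There is an absolute constant $C_0 \geq 16$ with the following property.
Let $k \geq 2$ be even, and suppose $m := \lfloor n/2k \rfloor \geq 4$. If
$h \in \calr_N$ and $N \leq m^k/2$, then
\[
\| M - h \|_{L^2([0,1]^n)} > e^{-C_0 k}/n.
\]
\end{prop}

\begin{proof}
Fix a smooth non-decreasing function $s$ that equals $0$ on $(-\infty,0]$
and $1$ on $[1,\infty)$. Put
\[
\varphi(t) := s(mt)\, s(m(1-t)), \qquad \Phi(t) := \int_0^t \varphi,
\qquad \phi := \varphi^{\otimes n}.
\]
Then $\varphi$ is supported in $[0,1]$, with $0 \leq \varphi \leq 1$, $\|
\varphi' \|_2^2 \leq Cm$ and $\| \varphi'' \|_2^2 \leq Cm^3$.

Arrange $2km$ of the coordinates into $k$ blocks of $m$ pairs each. Let
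$D_{b,j}$ be the difference of the two partial derivatives in the $j$th
pair of block $b$. In~\eqref{ET} take
\[
P_a(\partial) = Q_a(\partial) := \prod_{b=1}^k D_{b,a_b}, \qquad a \in
\{1,\dots,m\}^k.
\]
Then $T(h)$ is an $m^k \times m^k$ matrix, of rank at most $N$ by
Lemma~\ref{Lridge}.

We first compute $T(M)$. If $a_b \neq a'_b$ for some $b$, then
$P_a(\partial) P_{a'}(\partial) \phi$ changes sign when the coordinates of
the pair $(b,a_b)$ are swapped. Since $M$ is symmetric, $T(M)_{a,a'} = 0$.
For the diagonal entries, note that
\[
\int_0^t \!\! \int_0^t (\partial_x - \partial_y)^2 \varphi(x) \varphi(y) \,
dx \, dy = 2\varphi'(t) \Phi(t) - 2\varphi(t)^2.
\]
So~\eqref{Elayer} gives $T(M) = -\lambda \Id$, where
\[
\lambda = 2^k \int_0^1 \Phi^{n-2k} (\varphi^2 - \varphi' \Phi)^k \, dt.
\]
The integrand is non-negative because $k$ is even. On $J := [1 - 1/m, 1]$
we have $\varphi' \leq 0$ and $\Phi \geq 1 - 2/m \geq 4^{-2/m}$. Also $\int_J
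|\varphi'| = 1$ and $n \leq 5km/2$. Jensen's inequality on $J$ now yields
\begin{equation}\label{Elambda}
\lambda \geq 2^k 4^{-5k} \int_J |\varphi'|^k \geq 2^{-9k} m^{k-1}.
\end{equation}

We next claim that, for an absolute constant $C_1$,
\begin{equation}\label{Enorm}
\| T(f) \|_F \leq (C_1 m^{3/2})^k \| f \|_{L^2([0,1]^n)}.
\end{equation}
The adjoint of $T$ is the $k$th tensor power of the map
\[
S : X \mapsto \sum_{j,j'=1}^m X_{jj'} F_{jj'}, \qquad F_{jj'} := D_j D_{j'}
\varphi^{\otimes 2m},
\]
which acts on one block, multiplied by a fixed function of the remaining
coordinates with $L^2$ norm at most $1$. So it suffices to show that $\| S
\|^2 \leq Cm^3$.

Put $e_r := (\partial_x - \partial_y)^r \varphi^{\otimes 2}$. Then
\[
\| e_0 \|_2 \leq 1, \qquad \| e_1 \|_2^2 \leq Cm, \qquad \| e_2 \|_2^2 \leq
Cm^3, \qquad \tangle{e_2,e_0} = -\| e_1 \|_2^2.
\]
For $j \neq j'$, the function $F_{jj'}$ is odd under the swaps in the
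pairs $j,j'$, and even under the others. It is therefore orthogonal to all
members of the family except $F_{jj'}$ and $F_{j'j}$, and its squared norm
is at most $\| e_1 \|_2^4$. Moreover $\| F_{jj} \|_2 \leq \| e_2 \|_2$, and
$|\tangle{F_{jj}, F_{j'j'}}| \leq \| e_1 \|_2^4$ for $j \neq j'$. Hence
every absolute row sum of the Gram matrix of the family is at most $\| e_2
\|_2^2 + m \| e_1 \|_2^4 \leq Cm^3$. This proves~\eqref{Enorm}.

Finally, \eqref{Eidentity} gives $\| T(M-h) \|_F \geq \lambda
\sqrt{m^k/2}$. Together with~\eqref{Elambda} and~\eqref{Enorm}, this shows
that $\| M - h \|_2 \geq (2^9 C_1)^{-k} / (\sqrt2\, m)$, and $\sqrt2\, m <
n$.
\end{proof}

For errors below $e^{-n}$, three of the variables already give the right
order.

\begin{prop}\label{Pthree}
If $n \geq 3$ and $h \in \calr_N$, then $\| M - h \|_{L^2([0,1]^n)} \geq
2^{-n/2} (CN)^{-C}$. Consequently, if $\ell \geq n$ and $\ell$ exceeds an
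absolute constant, then
\begin{equation}\label{Esmall}
\log R_\infty(n,e^{-\ell}) \geq \log R_2(n,e^{-\ell}) \geq c\ell.
\end{equation}
\end{prop}

\begin{proof}
After fixing $x_4, \dots, x_n \in [0,\frac12]$, it suffices to show for
$n=3$ that the $L^2$ error on $[\frac12,1]^3$ is at least $(CN)^{-C}$. Use
orthonormal coordinates $(y,s) \in \R^2 \times \R$, with origin at the
center of this cube and with the $s$-axis along the diagonal.

Let $\chi$ be the autocorrelation of the bump function $\exp(-1/(1 -
100|y|^2))$, $|y| < \frac{1}{10}$. Then $\chi(y) = \int e^{i\tangle{\xi,y}}
\widehat\chi(\xi) \, d\xi$, where $\widehat\chi$ is radial and
non-negative. The bump is in the Gevrey class of order $2$, so
$\widehat\chi(\xi) \leq C e^{-c\sqrt{|\xi|}}$. Thus the moments $\mu_j :=
\int |\xi|^j \widehat\chi$ satisfy $c^j \leq \mu_j \leq (Cj)^{Cj}$ for $j
\geq 1$. By Jensen's inequality for the probability density $|\xi|^{2N}
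\widehat\chi / \mu_{2N}$,
\[
\mu_{2N+3}/\mu_{2N} \leq (\mu_{5N}/\mu_{2N})^{1/N} \leq (CN)^C.
\]

Fix a smooth function $\beta$ supported in $[-\frac1{10},\frac1{10}]$ with
$\int \beta = \sqrt3$. In~\eqref{ET} take $\phi := \chi(y) \beta(s)$, which
is supported in $[\frac12,1]^3$, and for $0 \leq a \leq N$ take
\[
P_a(\partial) := (\partial_{y_1} + i\partial_{y_2})^a (\partial_{y_1} -
i\partial_{y_2})^{N-a}, \qquad Q_a(\partial) := \partial_{x_1}
\partial_{x_2} \partial_{x_3} P_{N-a}(\partial).
\]
By~\eqref{Elayer}, $\int M \, \partial_{x_1} \partial_{x_2} \partial_{x_3}
\psi = -\int \psi(t,t,t) \, dt$ for smooth $\psi$ supported in the cube.
Since $\widehat\chi$ is radial, it follows that
\[
T(M)_{a,a'} = -\big( P_a(\partial) P_{N-a'}(\partial) \chi \big)(0) =
(-1)^{N+1} \mu_{2N}\, \delta_{a,a'}.
\]
The matrix $T(h)$ has size $N+1$ and rank at most $N$. Each function
$P_a(\partial) Q_{a'}(\partial) \phi$ is bounded pointwise by $C(\mu_{2N} +
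\mu_{2N+3})$. Therefore~\eqref{Eidentity} gives
\[
\mu_{2N} \leq \| T(M-h) \|_F \leq C(N+1)(\mu_{2N} + \mu_{2N+3}) \| M - h
\|_{L^2([1/2,1]^3)}.
\]
This proves the first assertion. For~\eqref{Esmall}, take logarithms and
use $\ell - \frac n2 \log 2 \geq \ell/2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{Tmain}(1)]
For $\ell > n$, use~\eqref{Esmall}. Suppose $2C_0 \leq \ell \leq n$, and
let $k$ be the largest even integer not exceeding $\ell/C_0$. Then $k \geq
\ell/2C_0$, and
\[
m = \lfloor n/2k \rfloor \geq n/4k \geq 4n/\ell \geq e + n/\ell.
\]
In particular $m \geq 4$. By Proposition~\ref{Pblocks}, $R_2(n,e^{-\ell}/n)
> m^k/2 \geq m^{k/2}$.
\end{proof}

\subsection{An upper bound}

To pass from Fourier series to networks we use a crude form of Barron's
theorem~\cite{B}. We include the proof.

\begin{lemma}\label{Lbarron}
Let $f(x) = \sum_\xi c_\xi e^{i\tangle{\xi,x}}$ be real-valued, with
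$\sum_\xi |c_\xi| (1 + \| \xi \|_1) \leq V$ and $V \geq 1$. For $0 < \eps
\leq \frac12$, there is a ReLU network with one hidden layer, of width at
most $Cn(V/\eps)^5$ and with parameters bounded by $CV/\eps$, that is within
$\eps$ of $f$ on $[0,1]^n$.
\end{lemma}

\begin{proof}
Discarding the terms with $\| \xi \|_1 > R := 4V/\eps$ costs at most
$\eps/4$. What remains is $V' \, \E \cos(\tangle{\xi,x} + \beta)$, for some
$V' \leq V$ and a random pair $(\xi,\beta)$ with $\| \xi \|_1 \leq R$.
Replace the expectation by the mean of $r$ independent samples.

Both functions are $VR$-Lipschitz for the sup norm. So their difference on
the cube is controlled, up to $\eps/4$, by its values on a grid of
$(CV/\eps)^{2n}$ points. At each point, Hoeffding's inequality bounds the
probability of a deviation above $\eps/4$ by $2\exp(-r\eps^2/32V^2)$. Hence
some choice of $r \leq Cn(V/\eps)^3$ samples avoids all such deviations.

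Finally, replace each cosine by its piecewise linear interpolant with mesh
$\eps/4V$ on $[-R,R]$. This costs at most $\eps/4$, and uses $C(V/\eps)^2$
neurons per sample.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{Tmain}(1)]
Put $\eps := e^{-\ell}/n$, $\Lambda := e + n/\ell$ and $\sigma := \min(1,
4\ell/n)$. In~\eqref{Elayer}, the range $t \leq 1 - \sigma$ is trivial if
$\sigma = 1$. Otherwise its contribution has $L^2$ norm at most
\[
\int_0^{1-\sigma} t^{n/2} \, dt \leq \frac2n e^{-2\ell} \leq \eps/3.
\]
It remains to approximate $\sigma F$, where $F$ is the average of ${\bf
1}_{[0,t]^n}$ over $1 - \sigma \leq t \leq 1$.

For such $t$, the $j$th Fourier coefficient of ${\bf 1}_{[0,t]}$ on $\R/\Z$
has modulus at most $\min(\sigma, 1/|j|)$ if $j \neq 0$, and at most $1$ if
$j = 0$. Let $\theta := 1/(2 \log \Lambda) \leq \frac12$ and $p := 2 -
\theta$. Since $\sigma \geq 1/\Lambda$,
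\[
\sum_{j \neq 0} \min(\sigma, 1/|j|)^p \leq \frac{2p}{p-1}\, \sigma^{p-1}
\leq 6 \sigma \Lambda^\theta \leq 12 \sigma.
\]
By taking products and applying Minkowski's inequality, the Fourier
coefficients $c_\alpha$ of $F$ satisfy
\[
\sum_{\alpha \in \Z^n} |c_\alpha|^p \leq (1 + 12\sigma)^n \leq e^{48\ell}.
\]

Let $F_0$ be the part of the Fourier series with $|c_\alpha| \geq \tau :=
\Lambda^{-108\ell}$. Then $\| F - F_0 \|_2^2 \leq \tau^\theta e^{48\ell} =
e^{-6\ell}$, so that
\[
\sigma \| F - F_0 \|_2 \leq 4\ell e^{-3\ell}/n \leq \eps/3.
\]
The real trigonometric polynomial $F_0$ has at most $e^{48\ell} \tau^{-2}$
terms. Each has $|c_\alpha| \leq 1$ and $\max_i |\alpha_i| \leq 1/\tau$.
Apply Lemma~\ref{Lbarron} to $1 - \sigma F_0$ with error $\eps/3$. Since $n
\leq \ell\Lambda$, the resulting width is at most $\Lambda^{C\ell}$.
\end{proof}

\section{Extension to the uniform norm}\label{Suniform}

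In the uniform norm the matrix~\eqref{ET} is chosen to imitate point
evaluations, and the identity matrix is replaced by a more elaborate test
matrix $\Psi$. We use two known results. For a function $f$ on $\{0,1\}^n$,
let $\deg_\delta f$ be the least degree of a real polynomial that is within
$\delta$ of $f$ at every point.

\begin{theorem}[\cite{BCWZ,dW,P}]\label{Tdegree}\hfill
\begin{enumerate}
\item For $2^{-n} \leq \delta \leq \frac13$, we have $\deg_\delta
\mathrm{OR}_n \asymp \sqrt{n \log(1/\delta)}$.
\item For $1 \leq r \leq n$, we have $\deg_{1/3} {\bf 1}_{x_1 + \cdots + x_n
\geq r} \asymp \sqrt{r(n+1-r)}$.
\end{enumerate}
\end{theorem}

For the lower bound we translate the cube to $[-\frac12,\frac12]^n$. This
changes $M$ by a constant, and so does not affect $R_\infty$. Throughout,
$\eta := 1/200$.

\subsection{From networks to matrices}

\begin{lemma}\label{Lmatrix}
Let $f : \R^n \to \R$ be $1$-Lipschitz for the sup norm, with $f(0) = 0$.
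Suppose $h \in \calr_N$ and $|h - f| \leq \eps \leq \frac14$ on
$[-\frac12,\frac12]^n$. Then for all finite families $U, V$ of points in
$[-\eta,\eta]^n$, there is a real matrix $H$, indexed by $U \times V$, with
\[
\rk H \leq 2n^2 N/\eps^2, \qquad |H(u,v) - f(u+v)| \leq 3\eps.
\]
\end{lemma}

\begin{proof}
Let $D := \lceil n/\eps^2 \rceil$. Let $\varphi$ be the density of a sum of
$2D+1$ independent symmetric random variables with values in
$[-\frac1{8D},\frac1{8D}]$, of which $2D$ are uniform and one has a smooth
density. Then $\varphi$ is smooth, is supported in $[-\frac38,\frac38]$, and
has variance at most $1/D$. Placing one derivative on each of $j$ uniform
factors shows that $\| \varphi^{(j)} \|_1 \leq (8D)^j$ for $j \leq 2D$.

Put $p_t(\xi) := \sum_{j<D} (-t\xi)^j/j!$, and let $|s|, |t| \leq \eta$. The
polynomial $p_s p_t - p_{s+t}$ involves only degrees $j$ between $D$ and
$2D$, with coefficients at most $(2\eta)^j/j!$ in modulus. Combining this
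with Taylor's formula for $\varphi$,
\[
\| p_s(\partial) p_t(\partial) \varphi - \varphi(\cdot - s - t) \|_1 \leq 2
\sum_{j=D}^{2D} \frac{(16\eta D)^j}{j!} \leq 2 \sum_{j \geq D} (16e\eta)^j
\leq 3 \cdot 4^{-D}.
\]
Set $\phi := \varphi^{\otimes n}$ and $P_u(\xi) = Q_u(\xi) := \prod_i
p_{u_i}(\xi_i)$. Then
\[
\| P_u(\partial) Q_v(\partial) \phi - \phi(\cdot - u - v) \|_1 \leq (1 + 3
\cdot 4^{-D})^n - 1 \leq \eps,
\]
and both functions are supported in the cube.

Take $H := T(h)$. By Lemma~\ref{Lridge}, $\rk H \leq nDN$. Since $|h| \leq
1$ on the cube, $H(u,v)$ is within $\eps$ of $\int h(x) \phi(x-u-v) \, dx$.
Replacing $h$ by $f$ costs another $\eps$. The resulting integral is within
$\sqrt{n/D} \leq \eps$ of $f(u+v)$.
\end{proof}

\subsection{The test matrix}

We first work with $27$ coordinates. Fix an integer $q \geq 1$, and put
\[
\rho := \frac{\eta}{2q}, \qquad L := \sum_{s=1}^q \frac1s, \qquad \nu(s) :=
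\frac{1}{sL} \quad (1 \leq s \leq q), \qquad \kappa := 2\max(1, L/5).
\]
Let $G := \Z/3q\Z$. Equip $X := \{1,\dots,9\} \times G$ and $Y := G^9$ with
their uniform probability measures.

For $x \in G$ and $j \in \{0,1,2\}$, let $[x]_j$ be the integer in $[-q,2q)$
congruent to $x - jq$. There is a unique $j(x)$ with $0 \leq [x]_{j(x)} <
q$. For $(a,x) \in X$ and $y \in Y$, define vectors $u(a,x), v(y) \in
[-\eta,\eta]^{27}$, with coordinates indexed by $(a',j) \in \{1,\dots,9\}
\times \{0,1,2\}$, by
\[
u(a,x)_{a',j} := \begin{cases} \rho [x]_j, & \text{if } (a',j) =
(a,j(x)),\\ -2q\rho, & \text{otherwise}, \end{cases}
\qquad v(y)_{a',j} := -\rho [y_{a'}]_j.
\]
If $x - y_a \equiv s$ with $|s| \leq q$, then $[y_a]_{j(x)} = [x]_{j(x)} -
s$. In that case,
\begin{equation}\label{Egadget}
\text{one coordinate of } u(a,x) + v(y) \text{ equals } \rho s, \text{ and
the rest are at most } -\rho q.
\end{equation}

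Define two probability densities on $X \times Y$, and their complex affine
combinations, by
\[
K^\pm((a,x),y) := 3q \sum_{s=1}^q \nu(s)\, {\bf 1}_{x - y_a \equiv \pm s},
\qquad K(z) := \frac{1+z}{2} K^+ + \frac{1-z}{2} K^-.
\]
We regard these as kernels of integral operators from $L^2(Y)$ to $L^2(X)$.

\begin{lemma}\label{Lkernel}
If $|z| \leq \kappa$, then $\| K(z) \| \leq 1$.
\end{lemma}

\begin{proof}
Apply $K(z)$ to the characters of $Y$. It fixes the constant $1$, and it
annihilates every character that depends on two or more coordinates. A
nontrivial character $e^{i\vartheta y_b}$ is sent to
\[
{\bf 1}_{a=b}\, e^{i\vartheta x} \sum_{s=1}^q \nu(s) (\cos \vartheta s - iz
\sin \vartheta s).
\]
The functions ${\bf 1}_{a=b}\, e^{i\vartheta x}$ have norm $\frac13$, and are
orthogonal to each other and to $1$. The partial sums of $\sum s^{-1} \sin
\vartheta s$ are bounded by $1 + \pi < 5$: for $0 < \vartheta \leq \pi$, split
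the sum at $s = 1/\vartheta$ and apply Abel summation to the tail. So the
last sum in the display has modulus at most $1 + |z| \min(1, 5/L) \leq 3$.
\end{proof}

Now take $m$ copies of this construction, where $27m \leq n$, and fix a
\textit{padding} vector in $[-2\eta,2\eta]^{n-27m}$. To a point of $X^m$
associate the concatenation $u$ of its $m$ vectors, followed by half of the
padding. Associate $v$ to a point of $Y^m$ in the same way. For $b \in
\{\pm1\}^m$, let $E_f(b)$ be the expectation of $f(u+v)$ under the density
$\bigotimes_i K(b_i)$. Under this density the distinguished coordinates
in~\eqref{Egadget} equal $\rho b_i s_i$, where $s_1, \dots, s_m$ are
independent with law $\nu$.

\begin{prop}\label{Ptest}
Let $f, h, \eps$ be as in Lemma~\ref{Lmatrix}. Suppose $\psi : \{\pm1\}^m \to
\R$ is orthogonal to all polynomials of degree less than $k$, and that
\[
\sum_b |\psi(b)| = 1, \qquad \Big| \sum_b \psi(b) E_f(b) \Big| \geq 4\eps.
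\]
Then $N \geq \eps^4 \kappa^{2k} / (2n^2)$.
\end{prop}

\begin{proof}
Consider the operator-valued polynomial
\[
\Psi(z) := \sum_b \psi(b) \bigotimes_{i=1}^m K(zb_i).
\]
In each tensor product, the coefficient of $z^j$ is a polynomial of degree
at most $j$ in $b$. Hence $\Psi$ vanishes to order at least $k$ at the
origin. By Lemma~\ref{Lkernel}, $\| \Psi(z) \| \leq 1$ for $|z| \leq \kappa$.
The Schwarz lemma now gives $\| \Psi(1) \| \leq \kappa^{-k}$.

Let $H$ be the matrix from Lemma~\ref{Lmatrix}, and let $\E$ denote the
average over $X^m \times Y^m$. Since $\E |\Psi(1)| \leq 1$, the hypothesis
yields $|\E [\Psi(1) H]| \geq 4\eps - 3\eps$. Also $|H| \leq 2\eta + 3\eps
\leq 1$ entrywise. So~\eqref{Etrace}, written with averages in place of
sums, gives
\[
\eps \leq \sqrt{\rk H}\, (\E H^2)^{1/2} \| \Psi(1) \| \leq \sqrt{2n^2
N/\eps^2}\; \kappa^{-k}. \qedhere
\]
\end{proof}

\subsection{The lower bound}

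The function $E_M$ takes many values, so we need a choice of $\psi$ with an
additional sign property. Below, $0^0 := 1$.

\begin{lemma}\label{Ldual}
Let $2^{-m} \leq \delta \leq \frac13$. There are an integer $k \geq \max(1,
c\sqrt{m \log(1/\delta)})$ and real numbers $\omega_0, \dots, \omega_m$ such
that $\sum_j |\omega_j| = 1$, $\omega_0 \geq \delta$, and:
\begin{enumerate}
\item $\sum_j \omega_j P(j) = 0$ for every polynomial $P$ of degree less than
$k$;
\item $\sum_j \omega_j z^j \geq 0$ for $0 < z < 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be the least degree of a univariate polynomial that is within
$\delta$ of $j \mapsto 0^j$ on $\{0,\dots,m\}$. Then $1 \leq k \leq m$, and
Theorem~\ref{Tdegree}(1) gives the stated lower bound on $k$.

The best error in degree $k-1$ exceeds $\delta$. By the alternation
theorem~\cite[Chapter 2]{Ch}, it equals the modulus of a $k$th divided
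difference of $0^j$ at some $k+1$ of the points, scaled so that its
coefficients have absolute sum $1$. Let $\omega$ be $(-1)^k$ times this
functional. Then $0$ is one of the nodes, and $|\omega_0| > \delta$. The
coefficient of the smallest node in a $k$th divided difference has sign
$(-1)^k$, so $\omega_0 > 0$. Property~(1) is clear. Property~(2) holds because
the $k$th derivative of $t \mapsto z^t$ has sign $(-1)^k$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{Tmain}(2)]
We may assume $\ell \geq 110$. If $n < 110$, then the asserted order is
$\ell$, and~\eqref{Esmall} applies. So let $n \geq 110$, and put
\[
\eps := e^{-\ell}, \qquad m := \lfloor n/27 \rfloor, \qquad q := \lceil
e^{\ell/3} \rceil, \qquad \delta := e^{-\min(n,\ell)/100}.
\]
Then $2^{-m} \leq \delta \leq \frac13$. Take $k$ and $\omega$ from
Lemma~\ref{Ldual}. Define $\psi(b) := \omega_j / \binom mj$, where $j$ is the
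number of entries $+1$ in $b$. Averaging a polynomial in $b$ over these level
sets gives a polynomial in $j$ of no larger degree. So $\psi$ is orthogonal
to all polynomials of degree less than $k$.

Let all entries of the padding be $-2\eta$. By~\eqref{Egadget}, $E_M(b) =
\rho\, \E \max_i b_i s_i$. This depends only on $j$; call it $E_j$. With $F(t)
:= \nu(\{1,\dots,t\})$, we have $E_0 < 0$ and
\[
E_j = \rho \sum_{t=0}^{q-1} (1 - F(t)^j) + 0^j E_0, \qquad 0 \leq j \leq m.
\]
Here $F(0) = 0$, and $0 < F(t) < 1$ for $0 < t < q$. Therefore
Lemma~\ref{Ldual} gives
\[
-\sum_j \omega_j E_j = \rho \sum_{t=0}^{q-1} \sum_j \omega_j F(t)^j + \omega_0
|E_0| \geq \rho\delta \geq \frac{e^{-\ell/2}}{800} \geq 4\eps.
\]
Since $L \geq \ell/3$, we also have $\kappa \geq \sqrt\ell$. Now
Proposition~\ref{Ptest} shows that
\[
\log R_\infty(n,e^{-\ell}) \geq c \sqrt{n \min(n,\ell)}\, \log \ell - 4\ell -
\log(2n^2).
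\]

If $\ell \leq n$, then the subtracted terms total at most $7\sqrt{n\ell}$, and
the theorem follows for large $\ell_0$. If $\ell > n$, then they total at most
$7\ell$. In that case, take a suitable fixed convex combination of this bound
and~\eqref{Esmall}.
\end{proof}

\subsection{The matching upper bound}\label{Supper}

\begin{proof}[Proof of the upper bound in Theorem~\ref{Tmain}(2)]
Put $\gamma := e^{-\ell}/4$. For an absolutely convergent trigonometric series
$f = \sum c_\xi e^{i\tangle{\xi,x}}$, define
\[
\| f \|_* := \sum_\xi |c_\xi| (1 + \gamma \| \xi \|_1).
\]
This norm is submultiplicative and translation invariant.

Convolve ${\bf 1}_{[\gamma/2,\,3/2]}$ twice with the uniform density on
$[-\gamma/4,\gamma/4]$, and extend the result with period $4$. We obtain a
function $\tau$ with values in $[0,1]$, equal to $0$ on $[-1,0]$ and to $1$ on
$[\gamma,1]$. For $j \neq 0$, its $j$th Fourier coefficient has modulus at most
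$C|j|^{-1} \min(1, (\gamma j)^{-2})$. Hence $\| \tau \|_* \leq C\ell$.

By Theorem~\ref{Tdegree}(1), or by exact interpolation if $\gamma < 2^{-n}$,
there is a polynomial $P$ of degree $k \leq C\sqrt{n \min(n,\ell)}$ that is
within $\gamma$ of $\mathrm{OR}_n$ on $\{0,1\}^n$. We may take $P$ multilinear
and symmetric. Then $P$ is within $\gamma$ of $1 - \prod_i (1 - y_i)$ on all of
$[0,1]^n$. Define
\[
f(x) := \int_0^1 P\big(\tau(x_1 - t), \dots, \tau(x_n - t)\big) \, dt.
\]
For $x \in [0,1]^n$, the integrand is within $\gamma$ of $1$ when $t \leq M(x) -
\gamma$, within $\gamma$ of $0$ when $t \geq M(x)$, and always within $\gamma$
of $[0,1]$. So $|f - M| \leq 2\gamma$ on the cube.

Let $a_j$ be the common coefficient of the monomials of degree $j$ in $P$. The
polynomial $P(z,\dots,z) = \sum_{j \leq k} \binom nj a_j z^j$ is bounded by $2$
on $[0,1]$. By Bernstein's bound for the growth of a polynomial off an
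interval, it is bounded by $2(3 + \sqrt8)^k$ on the unit circle. Hence $\binom
nj |a_j| \leq 2 \cdot 6^k$, and
\[
\| f \|_* \leq \sum_{j \leq k} \binom nj |a_j| \| \tau \|_*^j \leq 2(k+1)
(C\ell)^k.
\]
Apply Lemma~\ref{Lbarron} with $V = \max(1, \| f \|_*/\gamma)$ and error
$2\gamma$. The logarithm of the resulting width is at most $C(k \log \ell + \ell
+ \log n)$, as required.
\end{proof}

\appendix

\section{Further ramifications}

\subsection{Order statistics}

At fixed accuracy, the method determines the width for every order statistic.
In particular, the median requires $2^{\Theta(n)}$ neurons.

\begin{prop}\label{Porder}
Fix $0 < \eps \leq 10^{-4}$, and let $n$ be sufficiently large. For $1 \leq r
\leq n$, let $f$ be the $r$th largest coordinate. The least width of a ReLU
network with one hidden layer that is within $\eps$ of $f$ on $[0,1]^n$ is
$\exp \Theta\big(\sqrt{r(n+1-r)}\big)$, with constants depending only on
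$\eps$. The same holds for the least number of ridge functions.
\end{prop}

\begin{proof}
By reflecting the cube, we may assume $r \leq (n+1)/2$. For the upper bound,
repeat Section~\ref{Supper} with $\mathrm{OR}_n$ replaced by the threshold
function of Theorem~\ref{Tdegree}(2). The standard error reduction from
$\frac13$ to $\gamma$ multiplies the degree by $O(\log(1/\gamma))$.

For the lower bound, take $q = 1$, $m = \lfloor n/54 \rfloor$ and $r' := \min(r,
\lceil m/2 \rceil)$. Then $\rho = 1/400$ and $\kappa = 2$. The padding has at
least $n/2$ entries. Set $r - r'$ of them equal to $2\eta$, and the others equal
to $-2\eta$. By~\eqref{Egadget}, $E_f(b) = \rho(2g(b) - 1)$, where $g(b) \in
\{0,1\}$ indicates that at least $r'$ entries of $b$ equal $+1$.

By Theorem~\ref{Tdegree}(2), $k := \deg_{1/3} g \geq c\sqrt{rn}$. Linear
programming duality provides a function $\psi$, orthogonal to all polynomials of
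degree less than $k$, with $\sum |\psi| = 1$ and $\sum \psi g > \frac13$. Then
$\sum \psi E_f > 1/600 > 4\eps$, and Proposition~\ref{Ptest} gives $N \geq \eps^4
4^k/(2n^2)$.
\end{proof}

\subsection{Simplices and zonotopes}

The function $M$ is the support function of the standard simplex $\Delta \subset
\R^n$. The support function of a zonotope with $N$ generators is a linear
function plus $N$ ridge functions. So Proposition~\ref{Porder} has a geometric
reading.

\begin{cor}
Let $n$ be sufficiently large, and let $Z, Z' \subset \R^n$ be zonotopes. If
$\Delta + Z$ and $Z'$ are within $10^{-4}$ in the Hausdorff distance induced by
$\| \cdot \|_1$, then $Z$ and $Z'$ together have at least $2^{c\sqrt n}$
generators.
\end{cor}

We have not determined the constants in the exponents of Theorem~\ref{Tmain}. Nor
do we know whether the growth $2^{\Theta(\sqrt n)}$ persists for every fixed
uniform error below the trivial value $\frac12$.

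\end{document}
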